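\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title[Entropy Obstructions to Smooth Realization]{Entropy Obstructions to Smooth Realization of Orbit Equivalence Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Bernoulli shift of a non-amenable group is never orbit equivalent to an action by diffeomorphisms. More generally, it has only trivial homomorphisms to equivalence relations generated by bi-Lipschitz maps in finite dimension. Consequently no such relation is universal among countable Borel equivalence relations. We also prove that an action of a non-amenable group which is orbit equivalent to a smooth action is disjoint from all Bernoulli shifts, and therefore has zero entropy if it is free and ergodic. No integrability of the orbit equivalence is required, and the smooth action may be non-free and may carry a singular measure.
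\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the smooth realization problem up to orbit equivalence: given a measure-preserving action of a countable group, can its orbits be identified with those of a group of diffeomorphisms, or with those of the holonomy of a foliation? For amenable groups, the answer is classical:

\begin{theorem}[\cite{Dye}, \cite{OrnWei}]\label{DyeThm}
Every free ergodic action of a countably infinite amenable group is orbit equivalent to an irrational rotation of the circle.
\end{theorem}

Unless we say otherwise, an action is a measure-preserving Borel action of a countable group $\Gamma$ on a standard probability space, and freeness is meant almost everywhere. A Bernoulli shift is the action $(\gamma\omega)_g=\omega_{\gamma^{-1}g}$ on $(\Omega,\nu)=(K,\kappa)^\Gamma$, where $(K,\kappa)$ is a standard probability space and $\kappa$ is not a point mass.

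If one asks for a conjugacy with a smooth action, there are well-known obstructions coming from entropy; see \cite{KatTho} for $\Z^d$ and \cite{Bur} for non-amenable groups. These obstructions constrain individual group elements, which an orbit equivalence can alter drastically. (See \S\ref{Converse} below.) For Bernoulli shifts of Kazhdan groups, Popa \cite{Pop} showed that an orbit equivalence with a free action comes from a virtual conjugacy, so that the obstructions do apply to free models. That method says nothing about the free group $\F_2$, all of whose Bernoulli shifts are orbit equivalent to one another \cite{Bow1}. The closest earlier result for $\F_2$ concerns modular Borel actions, meaning those that preserve each member of a refining sequence of countable Borel partitions which separates points:

\begin{theorem}[\cite{Hjo}]\label{HjoThm}
There is no countable-to-one Borel map, defined on a conull subset of $\{0,1\}^{\F_2}$ with the uniform product measure, that sends orbits of the shift into orbits of a modular action.
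\end{theorem}

Kechris \cite{Kec2} and Epstein and Tsankov \cite{EpsTsa} extended this theorem of Hjorth to other non-amenable groups. A modular action is an action by isometries of an ultrametric space, and the proofs use the exact invariance of the partitions. We allow maps that stretch distances, and we do not require that they form a group.

\begin{definition}\label{LipDef}
Let $M$ be a Borel subset of a countable disjoint union $\bigsqcup_i\R^{d_i}$ of Euclidean spaces. A Borel equivalence relation $E$ on $M$ is \textbf{Lipschitz} if it is contained in the union of the graphs of countably many Lipschitz maps $\R^{d_i}\to\R^{d_j}$.
\end{definition}

The classes of such a relation are countable. Examples include the orbit relation of any countable group of $C^1$ diffeomorphisms of a second countable manifold, and the relation induced by a $C^1$ foliation on a transversal. (See \S\ref{Examples} below.)

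\begin{definition}\label{ModelDef}
A \textbf{homomorphism} from an action of $\Gamma$ on $(X,\mu)$ to an equivalence relation $E$ on $M$ is a Borel map $\theta:X\to M$ with $\theta(\gamma x)\mathrel{E}\theta(x)$ for all $\gamma\in\Gamma$ and almost all $x$. It is a \textbf{Lipschitz model} for the action if $E$ is Lipschitz and $\theta$ is countable-to-one on a conull set.
\end{definition}

Thus an orbit equivalence with a smooth action, equipped with any invariant Borel probability measure, is a Lipschitz model.

\begin{theorem}\label{MainThm}
Let $\theta$ be a homomorphism from a Bernoulli shift of a non-amenable group to a Lipschitz equivalence relation $E$. Then $\theta$ maps a conull set into a single class of $E$.
\end{theorem}

For the proof, we pull back the partitions into dyadic cubes. Off a small set, each group element moves a cell into a bounded number of cells, at every scale. A spectral gap forces most cells at a given scale to carry about the same amount of information, and this substitutes for the missing integrability. We are then able to contradict an entropy inequality of the kind found by Cs\'oka, Harangi, and Vir\'ag \cite{CHV}. (See \S\ref{InfoExp} and \S\ref{Distortion} below.) Together with Theorem \ref{DyeThm}, this settles the realization problem for all Bernoulli shifts:

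\begin{corollary}\label{OECor}
A Bernoulli shift of a countably infinite group $\Gamma$ is orbit equivalent to an action of some countable group by $C^1$ diffeomorphisms of a manifold if and only if $\Gamma$ is amenable.
\end{corollary}

As far as we know, this was undecided already for $\Gamma=\F_2$.

There is a parallel problem in descriptive set theory. A countable Borel equivalence relation $E$ is universal if every other one is Borel reducible to it, and weakly universal if every other one has a countable-to-one Borel homomorphism to it. Universal relations are generated by groups of homeomorphisms of compact spaces, and even by minimal subshifts \cite{FKSV}. Thomas \cite{Tho} showed that a free Borel action cannot generate a weakly universal relation, which leaves open the case of diffeomorphism groups with stabilizers and the case of pseudogroups.

\begin{corollary}\label{UnivCor}
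No Lipschitz equivalence relation is weakly universal. In fact, the orbit relation on the free part of $\{0,1\}^{\F_2}$, which is treeable, has no countable-to-one Borel homomorphism to a Lipschitz relation.
\end{corollary}

Corollary \ref{UnivCor} also covers interalgebraicity of finite tuples of complex numbers over a countable field. (See \S\ref{Examples} below.)

We next consider arbitrary actions. Two actions of $\Gamma$ are disjoint if the product measure is the only joining of them, that is, the only invariant measure on the product space with the given marginals.

\begin{theorem}\label{DisjThm}
If an action of a non-amenable group $\Gamma$ has a Lipschitz model, then it is disjoint from every Bernoulli shift of $\Gamma$.
\end{theorem}

A Lipschitz model does not visibly pass to a factor, so Theorem \ref{DisjThm} needs a separate argument. (See \S\ref{Joinings} below.) Recall that the Rokhlin entropy of an ergodic action is the infimum of the Shannon entropies of its countable generating partitions.

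\begin{corollary}\label{EntCor}
A free ergodic action of a non-amenable group that has a Lipschitz model has zero Rokhlin entropy.
\end{corollary}

For instance, every free action that is orbit equivalent to the action of $\SL_2(\Z)$ on $\R^2/\Z^2$ has zero Rokhlin entropy. The same conclusion was known for actions that are weakly compact in the sense of Ozawa and Popa \cite{OzaPop}; see \cite{Bow3}. The theorems of Austin \cite{Aus} and of Kerr and Li \cite{KerLi} comparing entropies across an orbit equivalence assume that its cocycle is integrable or has finite entropy; we assume nothing about the cocycle.

For a free ergodic action of a non-amenable group, we obtain the diagram
\[
\text{smooth}\implies\text{has a Lipschitz model}\implies\text{disjoint from Bernoulli}\implies\text{zero entropy},
\]
where ``smooth'' means conjugate to a $C^1$ action on a compact manifold. Each arrow is strict. (See \S\ref{Converse} below.) We do not characterize the actions that have Lipschitz models. The regularity in Definition \ref{LipDef} cannot be lowered to H\"older continuity, since a universal relation is generated by two bi-H\"older homeomorphisms of the middle-thirds Cantor set. (See \S\ref{Holder} below.) One case lies in between:

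\begin{question}
Does Theorem \ref{MainThm} remain true if the maps in Definition \ref{LipDef} are only locally H\"older of every exponent less than one?
\end{question}

Two inequalities for Bernoulli shifts are established in \S 2. We use them in \S 3 to prove Theorem \ref{MainThm} and Corollaries \ref{OECor} and \ref{UnivCor}, and in \S 4 to prove Theorem \ref{DisjThm} and Corollary \ref{EntCor}. Examples and counterexamples are collected in \S 5.

\section{Expansion Properties of Bernoulli Shifts}

In \S\S 2--4, $\Gamma$ is non-amenable unless otherwise indicated, and $(\Omega,\nu)$ is a Bernoulli shift of $\Gamma$. By F\o lner's criterion, there are $c>0$ and a finite symmetric set $S_0\ni 1$ with $|S_0F|\geq(1+c)|F|$ for all finite $F\subseteq\Gamma$. We fix a power $S$ of $S_0$ such that $|SF|\geq 2|F|$ for all finite $F$. If $a:\Gamma\to[0,\infty)$ is summable, then applying this to $F=\{a>t\}$ and integrating over $t>0$ gives
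\begin{equation}\label{Expand}
\sum_{g\in\Gamma}\max_{s\in S}a(s^{-1}g)\geq 2\sum_{g\in\Gamma}a(g).
\end{equation}

For a function $Y$ on a space with an action of $\Gamma$, we write $Y^\gamma(x)=Y(\gamma^{-1}x)$. We write $H$ for Shannon entropy, with natural logarithms, and $I(V;W)=H(V)-H(V\mid W)$ for mutual information. (See, e.g., \cite{CovTho}.) Suppose that $V$ takes at most $N$ values, and at most $C$ values on the intersection of each level set of $W$ with an event $G$. Conditioning on the indicator of $G$ gives a form of Fano's inequality:
\begin{equation}\label{Fano}
H(V\mid W)\leq\log 2+\log C+\mathbb{P}(G^c)\log N.
\end{equation}

\subsection{Expansion of Information}\label{InfoExp}

The following is a version for joinings of the entropy inequalities in \cite{CHV}. The use of a random order on the group goes back to Kieffer \cite{Kie}.

\begin{proposition}\label{InfoProp}
Let $\lambda$ be a joining of an action on $(X,\mu)$ with $(\Omega,\nu)$, and let $Y$ be a finite-valued measurable function on $X$. Then, with respect to $\lambda$,
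\[
I(Y;\omega)\leq\sum_{s\in S}H(Y^s\mid Y).
\]
In particular, $H(Y)\leq\sum_{s\in S}H(Y^s\mid Y)$ for every finite-valued measurable function $Y$ on $\Omega$.
\end{proposition}

\begin{proof}
Apply an increasing generating sequence of finite partitions of $K$ to each coordinate of $\omega$. The resulting mutual informations with $Y$ converge to $I(Y;\omega)$, so we may assume that $K$ is finite. For a finite-valued measurable function $Z$ on $X$, an element $g\in\Gamma$, and a set $A\subseteq\Gamma\setminus\{g\}$, put
\[
\delta_Z(g,A)=H(\omega_g)-H(\omega_g\mid Z,\omega|_A)\geq 0.
\]
This quantity does not decrease when $A$ is enlarged or $Z$ is refined, and by the martingale theorem it is continuous along increasing unions of sets $A$. Let $<$ be any linear order on $\Gamma$. The chain rule and the independence of the coordinates give, for finite $F\subseteq\Gamma$,
\[
I(Z;\omega|_F)=H(\omega|_F)-H(\omega|_F\mid Z)=\sum_{g\in F}\delta_Z\bigl(g,\{h\in F:h<g\}\bigr).
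\]
Letting $F$ increase to $\Gamma$, we obtain by monotone convergence
\[
I(Z;\omega)=\sum_{g\in\Gamma}\delta_Z\bigl(g,\{h\in\Gamma:h<g\}\bigr).
\]
Now order $\Gamma$ by independent uniform labels in $[0,1]$, and let $a_Z(g)$ be the expected value of the term indexed by $g$. Then $\sum_g a_Z(g)=I(Z;\omega)$.

Invariance of $\lambda$ gives $\delta_{Y^s}(sg,sA)=\delta_Y(g,A)$. Since the law of the order is invariant under left translation, $a_{Y^s}(g)=a_Y(s^{-1}g)$. The function $W=(Y^s)_{s\in S}$ refines each $Y^s$, so $a_W(g)\geq\max_s a_Y(s^{-1}g)$. By \eqref{Expand},
\[
2I(Y;\omega)\leq I(W;\omega)\leq I(Y;\omega)+H(W\mid Y)\leq I(Y;\omega)+\sum_{s\in S}H(Y^s\mid Y).
\]
For the last assertion, take the diagonal joining of $\Omega$ with itself.
\end{proof}

\subsection{Spectral Gap with Coefficients}

The next fact is well known; we include a proof along the lines of \cite{KecTsa}.

\begin{proposition}\label{GapProp}
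Given an action on $(X,\mu)$ and $\xi\in L^2(\mu\times\nu)$, put $\bar\xi(x)=\int\xi(x,\omega)\,d\nu(\omega)$. Then, for the diagonal action,
\[
\|\xi-\bar\xi\|_2\leq 2\sum_{s\in S}\|\xi^s-\xi\|_2.
\]
\end{proposition}

\begin{proof}
The map $\xi\mapsto\xi-\bar\xi$ is an equivariant orthogonal projection, so we may assume that $\bar\xi=0$. Write $L^2(\kappa)=\mathbb{C}\oplus L^2_0(\kappa)$ in each coordinate. This gives an orthogonal decomposition $\xi=\sum_F\xi_F$ over the non-empty finite sets $F\subseteq\Gamma$, with $\xi_F\in L^2(\mu)\otimes\bigotimes_{g\in F}L^2_0(\kappa)$ and $(\xi^s)_{sF}=(\xi_F)^s$. Put
\[
b_\xi(g)=\sum_{F\ni g}\frac{\|\xi_F\|_2^2}{|F|}.
\]
Then $\sum_g b_\xi(g)=\|\xi\|_2^2$ and $b_{\xi^s}(g)=b_\xi(s^{-1}g)$. By the Cauchy--Schwarz inequality,
\[
\sum_g|b_{\xi^s}(g)-b_\xi(g)|\leq\sum_F\Bigl|\|(\xi^s)_F\|_2^2-\|\xi_F\|_2^2\Bigr|\leq 2\|\xi\|_2\|\xi^s-\xi\|_2.
\]
Hence \eqref{Expand} yields $2\|\xi\|_2^2\leq\|\xi\|_2^2+2\|\xi\|_2\sum_s\|\xi^s-\xi\|_2$.
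\end{proof}

\section{Homomorphisms from Bernoulli Shifts}

\subsection{Partitions of Bounded Distortion}\label{Distortion}

\begin{definition}
A sequence $(Y_n)$ of countably-valued measurable functions on $\Omega$ has \textbf{bounded distortion} if, for all $\gamma\in\Gamma$ and $\eps>0$, there are a constant $C$ and a set $G$ with $\nu(G)\geq 1-\eps$ such that, for every $n$, the function $Y_n^\gamma$ takes at most $C$ values on the intersection of $G$ with each level set of $Y_n$.
\end{definition}

No relation between $C$ and $\eps$ is imposed, and the $Y_n$ may have infinite entropy.

\begin{proposition}\label{DistProp}
If $(Y_n)$ has bounded distortion, then there is $\delta>0$ such that every $Y_n$ has a level set of measure at least $\delta$.
\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence, the largest measure of a level set of $Y_n$ tends to zero. Let
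\[
J_n(\omega)=-\log\nu\{Y_n=Y_n(\omega)\},
\]
which is finite almost everywhere, and let $m_n$ be a median of $J_n$. Then $m_n\to\infty$.

We first show that $J_n/m_n\to 1$ in probability. Fix $\gamma$ and $\eps$, and take $C$ and $G$ as in the definition. Since $\nu$ is invariant, $e^{-J_n^\gamma(\omega)}$ is the measure of the level set of $Y_n^\gamma$ through $\omega$. So if $A$ is a level set of $Y_n$, the points of $A\cap G$ at which $J_n^\gamma\geq J_n+t$ lie in at most $C$ sets, each of measure at most $e^{-t}\nu(A)$. Summing over $A$,
\[
\nu\{J_n^\gamma-J_n\geq t\}\leq\eps+Ce^{-t}\qquad\text{for all $n$ and $t$.}
\]
Also, $J_n-J_n^\gamma$ has the same law as $J_n^{\gamma^{-1}}-J_n$, to which the same argument applies. Hence $(J_n^\gamma-J_n)/m_n\to 0$ in probability. The bounded functions $\psi_n=\min(J_n/m_n,2)$ therefore satisfy $\|\psi_n^s-\psi_n\|_2\to 0$ for each $s\in S$. By Proposition \ref{GapProp}, with $X$ a point, $\psi_n-\int\psi_n\,d\nu\to 0$ in $L^2$. As $1$ is a median of $\psi_n$, it follows that $\psi_n\to 1$ in probability, as required.

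Let $Z_n$ equal $Y_n$ where $J_n\leq 2m_n$, and equal a new symbol $*$ elsewhere. Then $Z_n$ is a function of $Y_n$ taking at most $e^{2m_n}+1$ values. By the previous paragraph, $\nu\{Z_n=*\}\to 0$ and
\[
H(Z_n)\geq\int_{\{J_n\leq 2m_n\}}J_n\,d\nu=(1+o(1))m_n.
\]
Given $\gamma$ and $\eps$, apply \eqref{Fano} with the event $G\cap\{Z_n\neq *\}$ to get
\[
H(Z_n^\gamma\mid Z_n)\leq\log(2C)+(\eps+o(1))\log(e^{2m_n}+1).
\]
Since $\eps$ is arbitrary, $H(Z_n^\gamma\mid Z_n)=o(m_n)$ for every $\gamma$. Proposition \ref{InfoProp} now gives $H(Z_n)=o(m_n)$, a contradiction.
\end{proof}

\subsection{Homomorphisms to Lipschitz Relations}

We use the maximum norm on Euclidean spaces, and all cubes are half-open.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $Y_n(\omega)$ be the dyadic cube of side $2^{-n}$ in $\bigsqcup_i\R^{d_i}$ that contains $\theta(\omega)$. Let $\phi_1,\phi_2,\dots$ be Lipschitz maps whose graphs cover $E$. Given $\gamma$ and $\eps$, choose $r$ so large that
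\[
G=\{\omega:\theta(\gamma^{-1}\omega)=\phi_j(\theta(\omega))\text{ for some }j\leq r\}
\]
has measure at least $1-\eps$. Under an $L$-Lipschitz map into $\R^d$, the image of a dyadic cube meets at most $(L+2)^d$ dyadic cubes of the same side. Adding these bounds for $\phi_1,\dots,\phi_r$ shows that $(Y_n)$ has bounded distortion.

Take $\delta$ as in Proposition \ref{DistProp}, and let $B_n$ be the union of the level sets of $Y_n$ of measure at least $\delta$. The sets $B_n$ decrease and have measure at least $\delta$, so they have a common point $\omega_0$. The cubes $Y_n(\omega_0)$ decrease to the point $z=\theta(\omega_0)$, and hence $\nu(\theta^{-1}(z))\geq\delta$. The preimage of the class of $z$ thus has positive measure. It is invariant up to null sets, so it is conull by the ergodicity of the shift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{OECor}]
Since $\Gamma$ is infinite, the shift is free and ergodic, and $\nu$ has no atoms. If $\Gamma$ is amenable, apply Theorem \ref{DyeThm}. If not, Theorem \ref{MainThm} shows that a Lipschitz model would map a conull set into a countable set with countable fibers, which is impossible.
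\end{proof}

\begin{proof}[Proof of Corollary \ref{UnivCor}]
The free part of $\{0,1\}^{\F_2}$ is conull for the uniform product measure. A countable-to-one Borel homomorphism from it to a Lipschitz relation would be a Lipschitz model for a Bernoulli shift of $\F_2$, and we have just seen that there is none.
\end{proof}

\begin{remark}
Proposition \ref{DistProp} also contains Theorem \ref{HjoThm}. Given a homomorphism $\theta$ to the orbit relation of a modular action, let $Y_n(\omega)$ be the cell of the $n$-th invariant partition that contains $\theta(\omega)$; the proof above applies with $C=r$.
\end{remark}

\section{Joinings with Bernoulli Shifts}\label{Joinings}

A smooth action can carry an amount of information proportional to $n$ at scale $2^{-n}$. We will show that only $o(n)$ of it can concern a Bernoulli shift. There are then long ranges of scales in which almost nothing is learned about the shift, and these ranges produce almost invariant vectors.

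\subsection{Random Dyadic Partitions}

\begin{lemma}\label{NormLemma}
Suppose that an action on $(X,\mu)$ has a Lipschitz model. Up to a null set, $X$ is a countable disjoint union of invariant Borel sets $X'$, each admitting an injective Borel map $\theta:X'\to[0,1)^d$, for some $d$, with the following property: for every $\gamma\in\Gamma$, there is a countable Borel partition of $X'$ on each piece of which $\theta^\gamma=\phi\circ\theta$ for some Lipschitz map $\phi$.
\end{lemma}

\begin{proof}
Let $\theta_0$ be the model. After discarding an invariant null set, it is countable-to-one and sends every orbit into a class. Enumerate $\Gamma$, and enumerate the unit lattice cubes of $\bigsqcup_i\R^{d_i}$. For such a cube $Q$, let $X'$ be the invariant set of those $x$ for which $Q$ is the first cube meeting $\theta_0(\Gamma x)$. For $x\in X'$, put $\theta_1(x)=\theta_0(\gamma_xx)$, where $\gamma_x$ is the first group element for which this point lies in $Q$. Then $\theta_1$ is a countable-to-one Borel homomorphism with values in $Q$, which we identify with $[0,1)^{d-1}$.

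By the Lusin--Novikov theorem (\cite{Kec1}, Theorem 18.10), there is a Borel map $c:X'\to\{2,3,\dots\}$ such that $\theta=(\theta_1,1/c)$ is injective. Partition $X'$ according to the value of $c^\gamma$ and the first map $\phi$ from Definition \ref{LipDef} for which $\theta_1^\gamma(x)=\phi(\theta_1(x))$.
\end{proof}

Assume for the rest of this subsection and the next that $X$ itself has a map $\theta$ as in Lemma \ref{NormLemma}. Let $U=[0,1)^d$, with Lebesgue measure $du$ and the trivial action. For $n\geq 0$, define on $X\times U$
\[
Y_n(x,u)=\lfloor 2^n(\theta(x)+u)\rfloor,
\]
taking integer parts in each coordinate. Then $Y_n$ takes at most $2^{d(n+1)}$ values and is a function of $Y_{n+1}$. The random translation $u$ keeps most points away from the boundaries of the cubes.

\begin{lemma}\label{ApproxLemma}
For all $\gamma\in\Gamma$ and $\eps>0$, every sufficiently large $k$ has the following property: for each $n\geq 0$, the function $Y_n^\gamma$ agrees, off a set of measure at most $\eps$, with a finite-valued measurable function of $(Y_{n+k},u)$.
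\end{lemma}

\begin{proof}
The pieces in Lemma \ref{NormLemma} have disjoint Borel images under $\theta$. Choose compact subsets of finitely many of these images whose union $D$ has $\theta_*\mu(D)>1-\eps/2$. The compact sets are at positive distance from one another, so the bounded map $\theta(x)\mapsto\theta^\gamma(x)$ is Lipschitz on $D$. Extend it to an $L$-Lipschitz map $\phi:\R^d\to\R^d$.

The point $z=2^{-n-k}Y_{n+k}(x,u)-u$ is within $2^{-n-k}$ of $\theta(x)$. Put $Z=\lfloor 2^n(\phi(z)+u)\rfloor$. If $\theta(x)\in D$ and $Z\neq Y_n^\gamma$, then some coordinate of $2^n(\theta^\gamma(x)+u)$ is within $L2^{-k}$ of an integer. For fixed $x$, each coordinate is uniformly distributed modulo one, so this has probability at most $2dL2^{-k}$. It suffices that $2dL2^{-k}\leq\eps/2$.
\end{proof}

\subsection{Conditional Densities}

Let $\lambda$ be a joining of $X$ with $\Omega$, and disintegrate it over $\Omega$ into measures $\lambda_\omega$ on $X$. Norms below refer to the product measure $m=\mu\times du\times\nu$. For a finite-valued measurable function $Z$ on $X\times U$, define $m$-almost everywhere
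\[
p_Z(x,u,\omega)=\frac{\lambda_\omega(A)}{\mu(A)},\qquad\text{where }A=\{x'\in X:Z(x',u)=Z(x,u)\}.
\]
This is the density with respect to $\nu$ of the law of $\omega$ given $(Z,u)$. In particular $\int p_Z\,d\nu=1$, and invariance of $\lambda$ gives $p_{Z^\gamma}=(p_Z)^\gamma$. Put
\[
i(Z)=\int_U I\bigl(Z(\cdot,u);\omega\bigr)\,du=\int p_Z\log p_Z\,dm.
\]
Write $Z\preceq Z'$ if $Z$ is a measurable function of $(Z',u)$. In that case $p_Z$ is the conditional expectation of $p_{Z'}$ given $(Z,u,\omega)$, with respect to $m$.

\begin{lemma}\label{DensLemma}
Let $Z$ and $Z'$ be finite-valued measurable functions on $X\times U$.
\begin{enumerate}
\item If $Z\preceq Z'$, then $\|p_{Z'}-p_Z\|_1^2\leq 2(i(Z')-i(Z))$.
\item If $Z=Z'$ off a set of measure at most $\eps$, then $\|p_{Z'}-p_Z\|_1\leq 6\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), taking conditional expectations gives $\int p_{Z'}\log p_Z\,dm=i(Z)$. So $i(Z')-i(Z)$ is the relative entropy of $p_{Z'}m$ with respect to $p_Zm$, and the claim is Pinsker's inequality.

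For (2), fix $u$, and let $A$ and $B$ be the subsets of $X$ on which $Z$ and $Z'$, respectively, take a given value. If $\mu(A\cap B)>0$, then
\[
\int\left|\frac{\lambda_\omega(A)}{\mu(A)}-\frac{\lambda_\omega(B)}{\mu(B)}\right|d\nu(\omega)\leq\frac{\mu(A\triangle B)+|\mu(A)-\mu(B)|}{\mu(A)}\leq\frac{2\mu(A\triangle B)}{\mu(A)}.
\]
Multiply by $\mu(A\cap B)$, sum over the values, and integrate over $u$. This shows that the set $\{Z=Z'\}$ contributes at most $4\eps$ to the norm. Its complement contributes at most $2\eps$.
\end{proof}

\subsection{Disjointness and Entropy}

\begin{proof}[Proof of Theorem \ref{DisjThm}]
Let $\lambda$ be a joining of the given action with $\Omega$. If $X'\subseteq X$ is invariant and has positive measure, the normalized restriction of $\lambda$ to $X'\times\Omega$ is again a joining: its second marginal is invariant and absolutely continuous with respect to the ergodic measure $\nu$. By Lemma \ref{NormLemma}, we may therefore assume that $X$ has a map $\theta$ as above. Put $p_n=p_{Y_n}$ and $i_n=i(Y_n)$. The sequence $(i_n)$ is non-decreasing.

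Fix $\eps>0$, and choose $k\geq 1$ as in Lemma \ref{ApproxLemma} for all elements of $S$. For each fixed $u$, we have $H(Y_n^s\mid Y_n)\leq H(Y_{n+k}\mid Y_n)+H(Y_n^s\mid Y_{n+k})$. Estimating the last term by \eqref{Fano} with $C=1$, and integrating over $u$, we get from Proposition \ref{InfoProp}
\[
i_n\leq|S|\bigl(dk+1+\eps d(n+1)\bigr)\log 2.
\]
Since $\eps$ was arbitrary, $i_n=o(n)$.

Keep $\eps$ and $k$ fixed. As $i_n=o(n)$, there are infinitely many $n$ with $i_{n+k}-i_n\leq\eps^2/2$. Take such an $n$ and an element $s\in S$, and let $Z$ be the approximation to $Y_n^s$ given by Lemma \ref{ApproxLemma}. Then $Y_n\preceq(Y_n,Z)\preceq Y_{n+k}$, so Lemma \ref{DensLemma}(1) gives $\|p_{(Y_n,Z)}-p_n\|_1\leq\eps$. By Lemma \ref{DensLemma}(2),
\[
\|p_{(Y_n,Y_n^s)}-p_n\|_1\leq 7\eps.
\]
The same bound holds with $s^{-1}$ in place of $s$. Translating that bound by $s$ gives $\|p_{(Y_n^s,Y_n)}-p_n^s\|_1\leq 7\eps$. Since $p_{(Y_n^s,Y_n)}=p_{(Y_n,Y_n^s)}$, we conclude that $\|p_n^s-p_n\|_1\leq 14\eps$.

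Let $\xi=\sqrt{p_n}$. Then $\|\xi^s-\xi\|_2^2\leq\|p_n^s-p_n\|_1\leq 14\eps$, and Proposition \ref{GapProp}, applied to $X\times U$, gives $\|\xi-\bar\xi\|_2\leq 2|S|\sqrt{14\eps}$. We have $\int\xi^2\,d\nu=1$ and $0\leq\bar\xi\leq 1$, so
\[
\|\xi-1\|_2^2=2\int(1-\bar\xi)\,dm\leq 2\int(1-\bar\xi^2)\,dm=2\|\xi-\bar\xi\|_2^2.
\]
Hence $\|p_n-1\|_1\leq\|\xi+1\|_2\|\xi-1\|_2\leq 22|S|\sqrt{\eps}$.

For $j\leq n$, the function $p_j$ is a conditional expectation of $p_n$, so it satisfies the same bound. As $n$ can be arbitrarily large and $\eps$ arbitrarily small, $p_j=1$ almost everywhere for every $j$. Thus there is $u\in U$ such that each $Y_j(\cdot,u)$ is independent of $\omega$ under $\lambda$. The corresponding partitions of $X$ increase and separate points, because $\theta$ is injective, so they generate the Borel sets. Therefore $\lambda=\mu\times\nu$.
\end{proof}

\begin{theorem}[\cite{Sew}]\label{SewThm}
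A free ergodic action of a countably infinite group with positive Rokhlin entropy $h$ factors onto every Bernoulli shift whose base has Shannon entropy at most $h$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{EntCor}]
If the entropy were positive, Theorem \ref{SewThm} would give a factor map onto a Bernoulli shift. The joining carried by its graph is not the product measure, contrary to Theorem \ref{DisjThm}.
\end{proof}

\section{The Class of Lipschitz Relations}

\subsection{Relations from Differential and Algebraic Geometry}\label{Examples}

A Lipschitz map from a subset of one Euclidean space to another extends to the whole space, one coordinate at a time. By second countability, it is therefore enough in Definition \ref{LipDef} to cover $E$ by the graphs of countably many partially defined, locally Lipschitz maps. Cutting a manifold into countably many Borel sets contained in charts shows that any countable pseudogroup of local $C^1$ diffeomorphisms generates a Lipschitz relation. This accounts for smooth actions and for foliations.

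The same holds for countable groups of bi-Lipschitz homeomorphisms of a complete doubling metric space $(T,\rho)$, such as $\mathbb{Q}_p^d$. Indeed, $(T,\rho^{1/2})$ has a bi-Lipschitz embedding into a Euclidean space by Assouad's theorem \cite{Ass}, and $\rho$ and $\rho^{1/2}$ have the same Lipschitz self-maps.

\begin{proposition}
Let $k\subseteq\mathbb{C}$ be a countable field. Call two points $x,y\in\bigsqcup_n\mathbb{C}^n$ interalgebraic if $k(x)$ and $k(y)$ have the same algebraic closure in $\mathbb{C}$. Then interalgebraicity is a Lipschitz relation.
\end{proposition}

\begin{proof}
The relation is Borel, as it is defined by countably many polynomial equations and inequations. Let $x\in\mathbb{C}^n$ and $y$ be interalgebraic, and let $V$ be the Zariski closure of $(x,y)$ over $k$. The extension $k(x,y)/k(x)$ is finite and separable. So the $k$-open set $V^\circ\subseteq V$ on which $V$ is smooth and the projection to $\mathbb{C}^n$ is an immersion is non-empty, and it contains the generic point $(x,y)$. Locally, $V^\circ(\mathbb{C})$ is the graph of a Lipschitz map on a subset of $\mathbb{C}^n$. There are countably many $V$, and each $V^\circ(\mathbb{C})$ is covered by countably many such graphs.
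\end{proof}

\subsection{Failure for H\"older Maps}\label{Holder}

The orbit relation of the shift on $\{0,1\}^{\F_2}$ is universal \cite{DJK}. List the elements $g_1,g_2,\dots$ of $\F_2$ in order of word length, and identify $\{0,1\}^{\F_2}$ with the middle-thirds Cantor set by $\omega\mapsto\sum_i 2\omega_{g_i}3^{-i}$. The ball of radius $r$ in $\F_2$ has $2\cdot 3^r-1$ elements. Hence if $s$ is a generator or the inverse of one, then $sg_i=g_j$ implies $i/9\leq j\leq 9i$. If two sequences first differ in position $i$, their distance is at least $3^{-i}$, while the distance between their images under $s$ is at most $3^{1-i/9}$. So the generators and their inverses are H\"older of exponent $1/9$, and Theorems \ref{MainThm} and \ref{DisjThm} both fail for H\"older maps.

\subsection{Strictness of the Implications}\label{Converse}

We treat the arrows of the diagram in \S 1 from left to right. Let $a,b\in\SL_2(\Z)$ freely generate a free group, with $a$ hyperbolic. This group acts freely on $\R^2/\Z^2$ with Haar measure,nd $a$ is ergodic. By Theorem \ref{DyeThm}, there is a transformation $T$ of infinite entropy with the same orbits as $a$. At almost every point, a non-zero power of $T$ acts as a non-zero power of $a$. So $T$ and $b$ define a free action of $\F_2$ with the same orbits as before. It has a Lipschitz model, but it is not smooth, since a $C^1$ map of a compact manifold has finite entropy. (See, e.g., \cite{KatHas}, \S 3.2.)

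Next, let $\Gamma=\F_2\times\Z$ act on $\{0,1\}^{\F_2}\times\R/\Z$ by the product of the shift and an irrational rotation. This action is free and ergodic. Its restriction to $\Z$ has zero entropy and so is disjoint from all Bernoulli shifts of $\Z$ \cite{Fur}; hence the action is disjoint from all Bernoulli shifts of $\Gamma$. But a Lipschitz model for it would also be one for its restriction to $\F_2$, which has a Bernoulli factor. Theorem \ref{DisjThm} rules this out.

Finally, Bowen \cite{Bow2} showed that a Bernoulli shift of a non-amenable group has an ergodic extension with zero Rokhlin entropy. Such an extension is free, and it is not disjoint from the shift.

\end{document}
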